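\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}

\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem{para}[equation]{}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\pic}{{\rm Pic}}
\newcommand{\bpic}{\overline{\rm Pic}}

\title[Set--theoretic complete intersections]{Finite subsets of projective spaces\\ as set--theoretic complete intersections}
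\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If $Z$ is a non--empty finite closed subset of the projective plane over a field $K$ of characteristic zero, then $Z$ is the intersection of two curves defined over $K$. In particular, every closed point of $\bP^2_\Q$ is a set--theoretic complete intersection, which answers an old question. When $K$ is algebraic over $\Q$ we prove the analogous statement in $\bP^n_K$ for every $n$. The classical construction is obstructed by a value of the Abel map of a union of concurrent lines, and we show how this value can be cancelled.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intr}

\subsection{}
A classical problem asks how many equations are needed to describe a closed subset of $\bP^n_K$. Kronecker showed that $n+1$ forms always suffice \cite{Kr}. Kneser lowered this to three for curves in $\bP^3$ over an algebraically closed field \cite{Kn}. His argument was extended to all dimensions by Storch \cite{St} and by Eisenbud and Evans \cite{EE}. By \cite{EE}, a closed subset of $\bP^n_K$ is the zero set of $n$ forms {\it provided that it contains a $K$--rational point}. This point serves as the centre of a projection.

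\begin{para}
For sets without rational points the first case to consider is that of a finite set $Z$. At least $n$ forms are needed, and $Z$ is called a set--theoretic complete intersection if $n$ forms with coefficients in $K$ suffice. In positive characteristic one can use Frobenius powers, in the manner of Cowsik and Nori \cite{CN}. In characteristic zero even the following question has, as far as we know, remained open: {\it is every closed point of $\bP^2_\Q$ the intersection of two curves?} It is the arithmetic companion of the well--known problem about connected curves in $\bP^3_\C$; for this circle of problems see the survey \cite{Ly}. We answer it affirmatively, in the following stronger form.
\end{para}

\begin{theorem}\label{th:main}
Let $K$ be a field of characteristic zero and let $Z\subset \bP^n_K$ be a non--empty finite closed subset. Assume either that $n\leq 2$, or that $K$ is algebraic over $\Q$. Then there exist forms $f_1,\ldots,f_n$ with coefficients in $K$ whose common zero set is $Z$. They can be chosen so that $f_2,\ldots,f_n$ define a smooth curve.
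\end{theorem}

Multiplying both equations of a finite plane set by the equation of a curve, we obtain the optimal form of Kronecker's theorem in the plane.

\begin{corollary}
Over a field $K$ of characteristic zero, every non--empty closed subset of $\bP^2_K$ is the zero set of two forms.
\end{corollary}

\begin{para}
We describe the method for $n=2$. Choose a general rational point $O$, and let $F$ be the union of the lines joining $O$ to the geometric points of $Z$. The Abel map of $F$ takes values in a vector space. A second equation cutting out $Z$ on $F$ exists only if the Abel image of $Z$ is zero, and in characteristic zero passing to a multiple $kZ$ does not help.

Therefore $F$ will not be one of our equations. We take an auxiliary curve $B$, and we construct a curve $G$ which meets $B$ only in $F\cap B$, and meets $F$ only in $Z\cup(F\cap B)$. At a point $P\in F\cap B$ the local equation of $G$ is $uF^{\rho m_P}+vB^{m_P}$, where $u,v$ are units and $\rho$ is independent of $P$. Then a power of $F^\rho/B$ is regular on $G$ and vanishes exactly on $Z$.

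The essential point is that the weights $m_P$ may vary with $P$. The weighted intersection has to be a hypersurface section of $B$, but it need not be one of $F$. Its Abel image on $F$ is what cancels the image of $kZ$.
\end{para}

\begin{para}
Two further ingredients are needed. First, the classes on $F$ obtained in this way can be added (Theorem \ref{th:add}), so there are enough of them. Second, the contact order $k$ must be large compared with the degree of $B$, while $B$ itself depends on $k$. We resolve this by treating $k$ as an indeterminate, which is meaningful because the target of the Abel map is a vector space.

For $n\geq 3$ the plane is replaced by a cone over a curve, and we use a theorem of Krishna and Srinivas on such cones over $\overline\Q$ \cite{KS}. This is the only place where the restriction on $K$ enters.

Addition and subtraction principles for complete intersections of points on {\it affine} varieties go back to Mohan Kumar \cite{MK}. Theorems \ref{th:sub} and \ref{th:add} play a similar role here, though their statements and proofs are different.
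\end{para}

\begin{para}
The article is organized as follows. Section \ref{s:prel} fixes the notation and contains two lemmas on zero--cycles. In section \ref{s:sub} we construct the curve $G$. Section \ref{s:bal} studies the classes provided by weighted intersections. Section \ref{s:cone} treats cones and the Abel map. The last section contains the proof of Theorem \ref{th:main}.
\end{para}

\section{Preliminaries and notations}\label{s:prel}

\subsection{Curves on a complete intersection surface}\label{ss:curves}
In the sequel $K$ has characteristic zero. We fix a geometrically integral complete intersection surface $X\subset\bP^n_K$ and a point $O\in X(K)$ such that $X\setminus\{O\}$ is smooth. The case $X=\bP^2$ is allowed. Let $\delta$ be the degree of $X$, write $\omega_X=\cO_X(\kappa)$, and let $H$ be the class of $\cO(1)$ on any subscheme.

A {\it form} is a homogeneous element of the coordinate ring of $X$, which is a normal Cohen--Macaulay domain. A {\it curve} on $X$ always means the divisor of a non--zero form of positive degree; it might be reducible or non--reduced. We use the same letter for a curve and for its equation, and $\deg A$ is the degree of the form $A$. The curve with equation $AB$ is denoted by $A\cup B$. We will use the following standard facts.

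\begin{enumerate}
\item[(a)] $H^1(X,\cO(l))=0$ for all $l$. Hence every section of $\cO_A(l)$ on a curve $A$ is the restriction of a form. Moreover, $A$ is Cohen--Macaulay and geometrically connected, it meets every component of any other curve, and $\omega_A=\cO_A(\kappa+\deg A)$.
\item[(b)] Assume that $A\cap B$ is finite. Then $A,B$ is a regular sequence, and every form which vanishes on the scheme $A\cap B$ belongs to the ideal $(A,B)$. Two sections of $\cO(l)$, given on $A$ and on $B$, glue to a section on $A\cup B$ whenever they agree on the scheme $A\cap B$.
\end{enumerate}

Assume that $A\cap B$ is finite and let $P$ be one of its points. We write $A_P$ for the Cartier divisor {\it on $B$} which is supported at $P$ and has local equation $A$. Symmetrically, $B_P$ is a Cartier divisor {\it on $A$}. Both have the same length $i_P(A,B)$, and we set $A\cdot B=\sum_Pi_P(A,B)\,P$.

A `general' form is a $K$--point of a suitable dense open set of the parameter space. Such points exist since $K$ is infinite. For the theorems of Bertini over $K$ see \cite{Jo}.

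\subsection{Cycles generated by complete intersections}
Let $\Theta\subset X$ be a finite closed set containing $O$. We denote by $\Lambda(\Theta)$ the $\Q$--vector space of zero--cycles spanned by those $B\cdot U$ for which $B\cap U$ is finite and disjoint from $\Theta$. The proof of the next lemma is a global version of the usual algorithm for intersection numbers of plane curves, cf. \cite[3.3]{Fu1}.

\begin{lemma}\label{lem:smooth}
$\Lambda(\Theta)$ is spanned by the cycles $B\cdot U$ with $B$ smooth and disjoint from $\Theta$.
\end{lemma}

\begin{proof}
Let $B\cdot U$ be a generator. Call $P\in B\cap U$ {\it bad} if the ideal $(B,U)$ is contained in $\mathfrak m_P^2$. If there is no bad point, and say $\deg B\geq\deg U$, then for a general form $w$ the curve $B+wU$ is smooth and misses $\Theta$, and we are done. In general we use induction on the sum of the numbers $i_P(B,U)$ over the bad points.

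Let $P$ be bad. Choose a smooth curve $L$ through $P$ which is not a component of $B\cup U$, and which misses $\Theta$ and the other points of $B\cap U$. By symmetry we can assume $i_P(L,B)\leq i_P(L,U)$. Choose a curve $V$ of large degree which contains the scheme $(L\cap B)\setminus\{P\}$ and misses $\Theta\cup(B\cap U)$. In particular, $V\cap B$ and $V\cap L$ are finite. After adding a general multiple of $L$ we can assume that $V$ is smooth. The form $VU$ vanishes on the scheme $L\cap B$, hence $VU=WB+LU_1$ for certain forms $W,U_1$. Thus
$$B\cdot U=B\cdot L+B\cdot U_1-B\cdot V .$$
The three intersections on the right miss $\Theta$, and the first and the last have no bad points.

Consider $B\cap U_1$. We have $i_P(B,U_1)<i_P(B,U)$. At the other points of $B\cap U$ the ideals $(B,U_1)$ and $(B,U)$ coincide. At any further point of $B\cap U_1$ the form $U$ is a unit, so $V\in(B,U_1)$ locally and the point is not bad. Hence the induction applies.
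\end{proof}

\begin{lemma}\label{lem:trace}
Let $K_1/K$ be a finite extension, and let $\nu:X_{K_1}\to X$ be the projection. Then $\nu_*$ maps the space $\Lambda(\{O\})$ of $X_{K_1}$ into the space $\Lambda(\{O\})$ of $X$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:smooth} it is enough to consider $B\cdot U$ with $B$ smooth and $O\notin B$. Normalize the equation of $B$ so that its value at a fixed $K$--rational representative of $O$ is $1$. The product of its distinct conjugates is a form over $K$, which defines the integral curve $B'=\nu(B)$. Choose a form $\ell$ over $K$ of degree $\deg U$ which is non--zero on $B'$. Write the norm of the rational function $U/\ell$ with respect to $B\to B'$ as a quotient $U'/U''$ of forms over $K$. By \cite[Proposition 1.4]{Fu2} and the projection formula,
$$\nu_*(B\cdot U)=B'\cdot U'-B'\cdot U''+\deg(B/B')\,(B'\cdot\ell).\qedhere$$
\end{proof}

\section{Subtraction of a weighted complete intersection}\label{s:sub}

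\subsection{} The next theorem is the basic construction of the article. It will be important that its bound $\rho_0$ depends on numerical data only.

\begin{theorem}\label{th:sub}
Let $A$ and $B$ be curves of degrees $a$ and $b$ such that $B$ is reduced and $\Sigma=A\cap B$ is finite. Let $\{m_P\}_{P\in\Sigma}$ be positive integers with maximum $M$. Assume that
\begin{enumerate}
\item[(i)] the divisor $\sum_Pm_PA_P$ is cut out on $B$ by a form $t$, say of degree $c$;
\item[(ii)] every irreducible component of $B$ contains a point $P\in\Sigma$ with $m_P=1$.
\end{enumerate}
Fix an integer $\rho\geq\rho_0:=(|\kappa|+a+Mb)\,\delta b+2$. Let $s\in H^0(A,\cO_A(\rho c))$ be a section with finitely many zeros, which near each $P\in\Sigma$ is a unit multiple of $B^{m_P}$. Let $Y$ be the set of zeros of $s$ outside $\Sigma$.

Then there exist a geometrically integral curve $G$ of degree $\rho c$ with $G|_A=s$, a form $\tau$, and an integer $\epsilon>0$, such that the divisor of $\tau$ on $G$ is $\epsilon\sum_{P\in Y}A_P$. In particular, $Y=\{G=\tau=0\}$. Moreover, $G$ is smooth at those points of $Y$ where $A$ is smooth.
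\end{theorem}

\begin{proof}
Set $N=\rho c$ and $n_P=\rho m_P$. Consider the ideal sheaves $\cI$ and $\cJ$ of $\cO_X$ which are trivial outside $\Sigma$, and whose stalks at $P\in\Sigma$ are
$$\cI_P=(A^{n_P},B^{m_P}),\qquad \cJ_P=(A^{n_P-1},B^{m_P-1}).$$
Since $A,B$ is a regular sequence, $\cI\cap(A)\cap(B)=AB\,\cJ$. Hence restriction to $A$ and to $B$ gives an exact sequence
\begin{equation}\label{eq:seq}
0\to\cJ(N-a-b)\to\cI(N)\to\cO_A(N)\big(-\textstyle\sum m_PB_P\big)\oplus\cO_B(N)\big(-\textstyle\sum n_PA_P\big)\to0 .
\end{equation}
The last map is onto at $P\in\Sigma$ since it sends $uA^{n_P}+vB^{m_P}$ to $(vB^{m_P},uA^{n_P})$.

{\em Step 1.} We show that $H^1(X,\cJ(N-a-b))=0$. Put $\cJ_j=(\cJ:B^j)$, so that $\cJ_0=\cJ$ and $\cJ_{M-1}=\cO_X$. For $0\leq j\leq M-2$ multiplication by $B$ gives an exact sequence
$$0\to\cJ_{j+1}(N-a-(j+2)b)\to\cJ_j(N-a-(j+1)b)\to\cL_j\to0,$$
where
$$\cL_j=\cO_B(N-a-(j+1)b)\Big(-\sum_{m_P>j+1}(n_P-1)A_P\Big).$$
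By (i) we have $NH\sim\sum_P n_PA_P$ on $B$. Therefore $\cL_j\simeq\cO_B(-a-(j+1)b)(E_j)$ with $E_j\geq\rho\sum_{m_P=1}A_P$. By (ii), $E_j$ has degree at least $\rho$ on every geometric component of $B$. Hence on every such component
$$\deg(\omega_B\otimes\cL_j^{-1})\leq(|\kappa|+a+Mb)\,\delta b-\rho<0 .$$
As $B$ is reduced, duality gives $H^1(B,\cL_j)=0$. The claim follows from \ref{ss:curves}(a) by descending induction on $j$.

{\em Step 2.} By (\ref{eq:seq}) and Step 1 there is a form $G_0\in H^0(\cI(N))$ which restricts to $s$ on $A$ and to $t^\rho$ on $B$. The same holds for $G=G_0+AB^Mw$, where $w$ is any form of degree $N-a-Mb>0$. These curves meet $A\cup B$ in the finite set $\Sigma\cup Y$, and the linear system spanned by them embeds $X\setminus(A\cup B)$. By Bertini, for general $w$ the curve $G$ is geometrically irreducible and generically reduced. Being Cohen--Macaulay, it is geometrically integral. Since $B$ is a unit along $Y$, the general $G$ is smooth at the points of $Y$ where $A$ is smooth.

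{\em Step 3.} Near $P\in\Sigma$ write $G=uA^{n_P}+vB^{m_P}$. Restricting to $A$ we see that $v$ is a unit, and restricting to $B$ we see that $u$ is a unit. Thus $(A^\rho/B)^{m_P}$ is a unit of $\cO_{G,P}$. Let $m$ be a common multiple of the numbers $m_P$. Since $G\cap B=\Sigma$, the quotient $A^{\rho m}/B^m$ is a regular section of $\cO_G(m(\rho a-b))$. It does not vanish on $\Sigma$, and outside $\Sigma$ it is a unit multiple of $A^{\rho m}$. By \ref{ss:curves}(a) it is the restriction of a form $\tau$, and we can take $\epsilon=\rho m$.
\end{proof}

\begin{remark}
If all the $m_P$ are equal to $m$, then $s/B^m$ already cuts out $Y$ on $A$, and nothing is gained. For non--constant weights $Y$ need not support any hypersurface section of $A$.
\end{remark}

\section{Balanced pairs and their classes}\label{s:bal}

\subsection{Definitions}
For a curve $A$ we set $\bpic(A)=(\pic(A)\otimes\Q)/\Q H$. Fix a finite closed set $\Theta\subset A$ containing $O$.

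\begin{definition}
A {\it balanced pair} for $(A,\Theta)$ consists of a reduced curve $B$, with $A\cap B$ finite and $B\cap\Theta=\emptyset$, and of a function $\lambda:A\cap B\to\Z$, such that $\sum_P\lambda_PA_P$ is linearly equivalent on $B$ to an integral multiple of $H$. Its {\it class} $[B,\lambda]\in\bpic(A)$ is the class of $\sum_P\lambda_PB_P$.

We denote by $\cR(A,\Theta)$ the set of those $\xi\in\bpic(A)$ for which $q\xi=[B,\lambda]$ for some integer $q>0$ and some balanced pair with $B$ geometrically integral.
\end{definition}

We can multiply $\lambda$ by any integer, so $\cR(A,\Theta)$ is stable under multiplication by $\Q$. We can also add an integer to $\lambda$ without changing the class. Hence we can always assume that $\min\lambda=0$.

\subsection{Moving and restriction}

\begin{lemma}\label{lem:move}
Let $(B,\lambda)$ be a balanced pair for $(A,\Theta)$. Assume that $\lambda\geq0$ and that $\lambda$ has a zero on every irreducible component of $B$. Fix a finite closed set $\Omega\subset A$ and an integer $d>0$. Then there is a balanced pair $(G,\lambda')$ for $(A,\Theta)$ such that
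\begin{enumerate}
\item[(a)] $G$ is geometrically integral, and $d$ divides $\deg G$;
\item[(b)] $A\cap G$ is the disjoint union of $A\cap B$ and of a non--empty set $Y$ with $Y\cap\Omega=\emptyset$;
\item[(c)] $\lambda'$ is zero on $A\cap B$ and is a positive constant on $Y$;
\item[(d)] $[G,\lambda']$ is a negative integral multiple of $[B,\lambda]$.
\end{enumerate}
In particular, $[B,\lambda]\in\cR(A,\Theta)$.
\end{lemma}

\begin{proof}
The weights $m_P=1+\lambda_P$ satisfy (i) and (ii) of Theorem \ref{th:sub}. Put $D=\sum m_PB_P$ and let $\rho$ be a large multiple of $d$. The line bundle $\cO_A(\rho c)(-D)$ is ample and globally generated. Choose a section $r$ which vanishes nowhere on $\Omega\cup\Theta\cup(A\cap B)$. Its zero set $Y$ is finite and non--empty. Apply Theorem \ref{th:sub} to the product $s$ of $r$ and the canonical section of $\cO_A(D)$. Let $\lambda'$ be $\epsilon$ on $Y$ and zero on $A\cap B$. The form $\tau$ shows that $(G,\lambda')$ is balanced. Its class is the class of $\epsilon\,{\rm div}(r)$, which is $-\epsilon[B,\lambda]$.
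\end{proof}

The next lemma allows us to discard an auxiliary curve on which the class is trivial.

\begin{lemma}\label{lem:restr}
Let $F$ and $C$ be curves with $F\cap C$ finite, and assume that $O\in\Theta\subset F\setminus C$. If $\xi\in\cR(F\cup C,\,\Theta\cup(F\cap C))$ and $\xi|_C=0$, then $\xi|_F\in\cR(F,\Theta)$.
\end{lemma}

\begin{proof}
Put $A=F\cup C$ and $d=\deg F$. By Lemma \ref{lem:move}, a non--zero multiple of $\xi$ is the class of a balanced pair $(B,\lambda)$, where $B$ is geometrically integral, $d$ divides $b=\deg B$, and $\min\lambda=0$. Since $\xi|_C=0$, after multiplying $\lambda$ by a positive integer we have $\sum_{P\in C}\lambda_PB_P\sim eH$ on $C$ with $e\in d\Z$.

Set $m_P=1+\lambda_P$. As $B$ misses $F\cap C$, the divisor $\sum m_PB_P$ splits into a part $D_F$ on $F$ and a part $D_C$ on $C$. The latter is cut out on $C$ by a form $s_C$ of degree $e+b$. Let $s_F$ be the canonical section of $\cO_F(D_F)$.

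Let $c$ be as in Theorem \ref{th:sub}, let $\rho$ be a large multiple of $d$, and put $j=(\rho c-e-b)/d$, which is a positive integer. Choose a section $r$ of $\cO_F(\rho c-\deg C)(-D_F)$ which vanishes nowhere on $\Theta\cup(F\cap B)\cup(F\cap C)$, and let $Y'$ be its zero set. The sections
$$C\,s_F\,r\ \ \mbox{on $F$},\qquad s_C\,F^j\ \ \mbox{on $C$}$$
have degree $\rho c$, and both vanish on the scheme $F\cap C$. Hence they glue to a section $s$ on $A$. Apply Theorem \ref{th:sub} to $s$; here $Y=Y'\cup(F\cap C)$. The resulting curve $G$ misses $\Theta$.

Near a point of $F\cap C$ we have $G=uF^j+vC$ with units $u,v$. Thus on $G$ the equation $A=FC$ is a unit multiple of $F^{j+1}$ there. Consequently the divisor of $\tau$ on $G$ is
$$\epsilon\sum_{P\in Y'}F_P+\epsilon(j+1)\sum_{P\in F\cap C}F_P .$$
These coefficients, extended by zero to $F\cap B$, make $G$ a balanced pair for $(F,\Theta)$. Its class is that of $\epsilon\,{\rm div}(r)+\epsilon(j+1)\,C|_F$, which equals $-\epsilon[B,\lambda]|_F$ in $\bpic(F)$.
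\end{proof}

\subsection{Additivity}

\begin{theorem}\label{th:add}
$\cR(A,\Theta)$ is a $\Q$--linear subspace of $\bpic(A)$.
\end{theorem}

\begin{proof}
Let $\xi_1,\xi_2\in\cR(A,\Theta)$. For $j=1,2$ represent a negative multiple of $\xi_j$ by a balanced pair $(B_j,\lambda_j)$ with $B_j$ geometrically integral and $\min\lambda_j=0$. Apply Lemma \ref{lem:move} to the first pair with $\Omega=A\cap B_2$, obtaining $(G_1,\lambda_1')$ and $Y_1$. Then apply it to the second pair with $\Omega=A\cap G_1$, obtaining $(G_2,\lambda'_2)$ and $Y_2$. After multiplying the $\lambda_j'$ by positive integers we have $[G_j,\lambda'_j]=q\xi_j$ with a common $q>0$.

Let $\tau_j$ be a form which cuts out $\sum_P\lambda'_{j,P}A_P$ on $G_j$. By construction $Y_1\cap G_2=Y_2\cap G_1=\emptyset$. Hence $G_1\neq G_2$, the curve $B=G_1\cup G_2$ is reduced, and $\tau_1,\tau_2$ vanish nowhere on the finite scheme $\Delta=G_1\cap G_2$.

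The sections $\tau_1$ and $\tau_2$ need not glue, so we correct them. Choose a curve $C_2$ of large degree which misses $\Theta\cup\Delta\cup(A\cap B)$. Then choose a form $C_1$ of degree $\deg(\tau_2C_2)-\deg\tau_1$, general subject to the condition
$$\tau_1C_1=\tau_2C_2\quad\mbox{on the scheme $\Delta$}.$$
In large degree such forms exist, and the forms vanishing on $\Delta$ have no other common zero. Therefore $C_1$ misses $\Theta\cup\Delta\cup(A\cap B)$ and also $C_2\cap(A\cup B)$.

Put $A^+=A\cup C_1\cup C_2$ and $\Theta^+=\Theta\cup(A\cap C_1)\cup((A\cup C_1)\cap C_2)$. The set $\Theta^+$ is finite and disjoint from $B$. The sections $\tau_jC_j$ on $G_j$ glue to a section on $B$. Its divisor is $\sum_P\lambda_PA^+_P$, where
$$\lambda=\lambda'_j\ \mbox{ on $Y_j$},\qquad \lambda=1\ \mbox{ on $C_j\cap G_j$}\quad(j=1,2),\qquad\lambda=0\ \mbox{ elsewhere}.$$
So $(B,\lambda)$ is balanced for $(A^+,\Theta^+)$. Since $\lambda$ vanishes on $C_2\cap G_1$ and on $C_1\cap G_2$, Lemma \ref{lem:move} gives $\xi:=[B,\lambda]\in\cR(A^+,\Theta^+)$.

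The restriction $\xi|_{C_j}$ is represented by the hypersurface section $G_j|_{C_j}$, hence it is zero. On the other hand, $\xi|_A=q(\xi_1+\xi_2)$. Now Lemma \ref{lem:restr} removes first $C_2$ and then $C_1$, and we get $q(\xi_1+\xi_2)\in\cR(A,\Theta)$.
\end{proof}

By the cycle of an effective Cartier divisor on a curve we mean the sum of its points counted with their lengths. We extend this linearly to $\Q$--Cartier divisors.

\begin{corollary}\label{cor:real}
Let $F$ be a curve all of whose components contain $O$, and assume that $O\in\Theta\subset F$. Let $\zeta\in\Lambda(\Theta)$ be supported on $F$. Then $\zeta$ is the cycle of a $\Q$--Cartier divisor on $F$, supported outside $\Theta$, whose class belongs to $\cR(F,\Theta)$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:smooth} we can write $\zeta=\sum_jq_j\,(B_j\cdot U_j)$, where $q_j\in\Q$ and the $B_j$ are smooth and miss $\Theta$. Each $B_j$ is geometrically integral, and $F\cap B_j$ is finite. Choose a smooth curve $C$ which contains all the points of the sets $(B_j\cap U_j)\setminus F$, and which misses $\Theta$ and all the sets $F\cap B_j$. Put $A=F\cup C$.

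For $P\in A\cap B_j$ set $\lambda_{j,P}=i_P(B_j,U_j)/i_P(B_j,A)$. As $B_j$ is smooth and $B_j\cap U_j\subset A$, the $\Q$--divisor $\sum_P\lambda_{j,P}A_P$ is the divisor of $U_j$ on $B_j$. Hence the class of $D_j=\sum_P\lambda_{j,P}(B_j)_P$ belongs to $\cR(A,\Theta\cup(F\cap C))$. The cycle of $D_j$ is $B_j\cdot U_j$.

By Theorem \ref{th:add} the class of $D=\sum_jq_jD_j$ belongs to the same space. The cycle of $D$ is $\zeta$, which has no points on $C$. Since $C$ is smooth, $D|_C=0$. Now use Lemma \ref{lem:restr}.
\end{proof}

\section{Cones and the Abel map}\label{s:cone}

\subsection{The Abel map of a union of rulings}\label{ss:abel}
Let $x_0,\ldots,x_{n-1},y$ be coordinates on $\bP^n$ and put $O=(0:\cdots:0:1)$. Let $\Gamma$ be a smooth complete intersection curve in the hyperplane $\{y=0\}$; for $n=2$ it is the whole line. From now on $X$ is the cone over $\Gamma$ with vertex $O$. It satisfies the assumptions of \ref{ss:curves}.

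Let $F$ be a curve on $X$ whose equation does not involve $y$. It is a union of rulings, possibly with multiplicities. We assume that $x_0$ has no zero on $\Gamma\cap F$.

Let $S$ be the ring of functions of the finite scheme $\Gamma\cap F$. Let $S_i\subset S$ be the space of quotients $g/x_0^i$, where $g$ is a form of degree $i$ in $x_0,\ldots,x_{n-1}$. Then $S_0=K$ and $S_iS_j\subset S_{i+j}$. Fix $i_0\geq2$ such that $S_i=S$ for all $i\geq i_0$. We write $\overline S$ for the reduction of $S$, and $\overline S_i$ for the image of $S_i$ in it. With $\eta=y/x_0$ we have $F\setminus\{O\}={\rm Spec}\,S[\eta]$.

For a monic polynomial $p$ let $\sigma_i(p)$ be the $i$--th power sum of its roots, expressed through its coefficients by Newton's identities. In particular, $\sigma_0(p)=\deg p$.

\begin{lemma}\label{lem:newton}
A monic polynomial $p\in S[\eta]$ of degree $N$ is the restriction of $U/x_0^N$ for some form $U$ of degree $N$ with $U(O)=1$ if and only if $\sigma_i(p)\in S_i$ for all $i\geq1$.
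\end{lemma}

\begin{proof}
The first condition says that the coefficient of $\eta^{N-i}$ belongs to $S_i$ for every $i$. Since $S_iS_j\subset S_{i+j}$ and $\Q\subset K$, the statement follows from Newton's identities.
\end{proof}

\begin{para}
Let $D$ be a Cartier divisor on $F$ supported outside $O$. Its restriction to ${\rm Spec}\,\overline S[\eta]$ is the divisor of a quotient $p/p'$ of monic polynomials. Their degrees may depend on the point of ${\rm Spec}\,\overline S$, and we regard them as elements of $\overline S$. The {\it Abel map} is defined by
$$\alpha(D)=\big(\sigma_i(p)-\sigma_i(p')\big)_{0\leq i\leq i_0}\ \in\ \bigoplus_{i=0}^{i_0}\overline S/\overline S_i .$$
It is additive, and by Lemma \ref{lem:newton} it vanishes on the divisors of forms which are non--zero at $O$. A principal divisor supported outside $O$ is the difference of two such divisors, and every line bundle on $F$ is represented by a divisor supported outside $O$. Hence $\alpha$ induces a $\Q$--linear map on $\bpic(F)$, denoted by the same letter. The construction commutes with extension of $K$.
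\end{para}

\begin{example}
Take $X=\bP^2$, put $x=x_1/x_0$, and let $F$ consist of the lines $f(x)=0$, where $f$ is irreducible of degree $d\geq3$. A closed point $Z=\{f(x)=0,\ \eta=h(x)\}$ has $\alpha(kZ)=k\,(0,h,h^2,\ldots)$. If $Z$ does not lie on a line then $h\notin\overline S_1$, so no curve meets $F$ exactly in $Z$.

On the other hand, the class of a balanced pair can have non--zero Abel image. The conic $Q=\{x\eta=1\}$ meets $F$ in $O$ and in a closed point $W$ of degree $d$. As $Q\simeq\bP^1$, the divisor $2W$ is cut out on $Q$ by a curve $B$ of degree $d$, which can be taken smooth. Then $Q$ cuts out $2W$ on $B$. So the function $\lambda$ which is $2$ at $W$ and zero elsewhere makes $B$ a balanced pair. The component of $\alpha([B,\lambda])$ in $\overline S/\overline S_1$ is $2/x\neq0$.
\end{example}

\subsection{Points of the same ruling}
We will use the following result.

\begin{theorem}[Krishna--Srinivas \cite{KS}]\label{th:KS}
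Let $R=\bigoplus_{i\geq0}R_i$ be a two--dimensional normal graded domain, finitely generated over $R_0=\overline\Q$. Then the Chow group of zero--cycles of ${\rm Spec}\,R$ is trivial, and every finitely generated projective $R$--module is free.
\end{theorem}

If $\mathfrak m$ is the ideal of a smooth closed point of ${\rm Spec}\,R$, then a generator of ${\rm Ext}^1_R(\mathfrak m,R)\simeq R/\mathfrak m$ presents $\mathfrak m$ as a quotient of a projective module of rank two \cite{Se}. Hence $\mathfrak m$ is generated by two elements.

\begin{proposition}\label{prop:ruling}
Assume that $n=2$ or that $K$ is algebraic over $\Q$. Let $P$ be a closed point of $X\setminus(\Gamma\cup\{O\})$, and let $P_0\in\Gamma$ be its projection from $O$. If $P$ and $P_0$ have the same residue field, then $P-P_0\in\Lambda(\{O\})$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:trace} it is enough to prove the statement over the algebraic closure of $K$. If $n=2$ then every point is the intersection of two lines, and we are done. So assume that $K=\overline\Q$.

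The affine surface $X\setminus\Gamma$ is the spectrum of the homogeneous coordinate ring of $\Gamma$, which is normal. By Theorem \ref{th:KS} the ideal of $P$ has two generators. Let $B$ and $U$ be their homogenizations, not divisible by $y$. Then $B\cap U$ is finite, and $B\cdot U=P+E$ for a cycle $E$ on $\Gamma$. One of the two forms, say $B$, is non--zero at $O$, so we can assume that it is monic in $y$. The projection $B\to\Gamma$ is finite and flat, and the norm of $U$ is the resultant $W={\rm Res}_y(B,U)$. Hence the divisor of $W$ on $\Gamma$ is $P_0+E$. As $\Gamma$ is the curve $\{y=0\}$ of $X$, we get $P-P_0=B\cdot U-\Gamma\cdot W\in\Lambda(\{O\})$.
\end{proof}

\section{The proof of Theorem \ref{th:main}}\label{s:proof}

\subsection{The set--up}
We use induction on $n$, the case $n=1$ being clear. Let $n\geq2$. Choose a $K$--point $O\notin Z$ which lies on no line joining two geometric points of $Z$. Choose coordinates such that $O=(0:\cdots:0:1)$, and such that $x_0$ and $y$ have no zeros on $Z$. The projection from $O$ maps the reduced scheme $Z$ isomorphically onto a subscheme $Z_0$ of $\{y=0\}=\bP^{n-1}$.

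By induction, $Z_0$ is the zero set of a form on a smooth complete intersection curve $\Gamma\subset\bP^{n-1}$. Let $X$ be the cone over $\Gamma$, and let $F$ be the curve defined on $X$ by this form. We are in the situation of \ref{ss:abel}. The ring $\overline S$ is the ring of functions of $Z_0$, and $Z$ is given in ${\rm Spec}\,\overline S[\eta]$ by an equation $\eta=h$ with $h\in\overline S$. Put
$$\Theta=Z\cup\{O\},\qquad {\bf h}=(0,h,h^2,\ldots,h^{i_0})\in\bigoplus_{i=0}^{i_0}\overline S/\overline S_i .$$

\subsection{An indeterminate multiple of $Z$}
Let $T$ be an indeterminate. We apply section \ref{s:bal} over the field $K(T)$.

\begin{proposition}\label{prop:generic}
Over $K(T)$ there exist a balanced pair $(B,\lambda)$ for $(F,\Theta)$, with $B$ geometrically integral, and an integer $q>0$, such that $\alpha([B,\lambda])=qT\,{\bf h}$.
\end{proposition}

\begin{proof}
For $P\in Z$ let $\mu_P$ be the multiplicity of $F$ along its component through $P$. By Proposition \ref{prop:ruling} the cycle $\zeta_1=\sum_{P\in Z}\mu_P(P-P_0)$ is a $\Q$--linear combination of complete intersections which are defined over $K$ and miss $O$.

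For $\gamma\in K(T)\setminus K$ let $\zeta_\gamma$ be the image of $\zeta_1$ under the automorphism $y\mapsto\gamma y$ of $X_{K(T)}$. It is supported on $F$. The image of a $\overline K$--point of $X\setminus\{O\}$ either lies on $\Gamma$ or is not defined over $\overline K$, so it does not belong to $\Theta$. Therefore $\zeta_\gamma\in\Lambda(\Theta)$.

By Corollary \ref{cor:real}, $\zeta_\gamma$ is the cycle of a $\Q$--Cartier divisor whose class $\xi_\gamma$ lies in $\cR(F,\Theta)$. Restriction to the reduced curve divides the coefficients of the cycle by the multiplicities $\mu_P$. So this restriction is the divisor of $(\eta-\gamma h)/\eta$, and
$$\alpha(\xi_\gamma)=(0,\gamma h,\gamma^2h^2,\ldots,\gamma^{i_0}h^{i_0}).$$

By the non--vanishing of Vandermonde determinants there are rational numbers $u_1,\ldots,u_{i_0}$ with $\sum_lu_ll^i=1/i$ for $1\leq i\leq i_0$. Similarly, there are rational numbers $w_1,\ldots,w_{i_0+1}$ with $\sum_jw_jg(j)=g'(0)$ for every polynomial $g$ of degree at most $i_0$. Put $\gamma_{lj}=l(1+jT)$. Then
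$$\sum_{l,j}u_lw_j\gamma_{lj}^{\,i}=\frac1i\cdot iT=T\qquad(1\leq i\leq i_0).$$
Hence $\xi=\sum_{l,j}u_lw_j\,\xi_{\gamma_{lj}}$ satisfies $\alpha(\xi)=T\,{\bf h}$, and $\xi\in\cR(F,\Theta)$ by Theorem \ref{th:add}.
\end{proof}

\subsection{Specialization}
Take $(B,\lambda)$ from Proposition \ref{prop:generic}, normalized by $\min\lambda=0$ and $B(O)=1$. Put $m_P=1+\lambda_P$ and $M=\max m_P$. Let $t$ be a form which cuts out $\sum m_PF_P$ on $B$, and let $c>0$ be its degree.

The restriction of $B$ to $F\setminus\{O\}$ is a monic polynomial in $\eta$. By Hensel's lemma it factors according to the points of $F\cap B$. So the divisor $D=\sum m_PB_P$ is defined by a monic polynomial $p\in (S\otimes K(T))[\eta]$. We have $\alpha(D)=qT\,{\bf h}$. The vanishing of the component $i=0$ says that $p$ has the same degree $e$ over all the points of ${\rm Spec}\,S$.

These data extend over a dense open subset of the $T$--line. We shrink it so that the following hold. The curves $B$ are geometrically integral and miss $\Theta$. The family of schemes $F\cap B$ is the disjoint union of finite flat families, one for each value of $m_P$. The equalities describing the divisors of $t$ and of $p$ hold in the family.

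Consequently, for all but finitely many $\theta\in K$, the substitution $T=\theta$ gives a curve $B_\theta$ over $K$, disjoint from $\Theta$, and weights on $F\cap B_\theta$ which satisfy (i) and (ii) of Theorem \ref{th:sub} with $A=F$. The weighted divisor on $F$ is defined by a monic polynomial $p_\theta\in S[\eta]$ of degree $e$, and in $\overline S$ we have
\begin{equation}\label{eq:spec}
\sigma_i(p_\theta)\equiv q\theta\,h^i\pmod{\overline S_i}\qquad(i\geq1).
\end{equation}
For $i\geq i_0$ this condition is empty. The numbers $\deg B$, $M$, $c$, $e$, $q$, and hence also $\rho_0$, {\it do not depend on $\theta$}.

\subsection{The equations}
Choose $\rho\geq\rho_0$ so large that $k=\rho c-e\geq i_0$ and that $\theta=-k/q$ is not one of the finitely many excluded values.

By (\ref{eq:spec}), for $1\leq i\leq k$ there is an $a_i\in S_i$ such that $a_i-\sigma_i(p_\theta)$ reduces to $kh^i$ in $\overline S$. Let $r\in S[\eta]$ be the monic polynomial of degree $k$ with
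$$\sigma_i(r)=a_i-\sigma_i(p_\theta)\qquad(1\leq i\leq k).$$
Its reduction is $(\eta-h)^k$. Let $\widetilde h\in S$ be a lift of $h$. The nilradical of $S$ is principal, since $\Gamma$ is smooth. After adding a nilpotent constant to $r$ we can assume that $r(\widetilde h)$ generates it. This changes only power sums of index $i\geq k\geq i_0$.

Thus $\sigma_i(p_\theta r)\in S_i$ for all $i\geq1$. By Lemma \ref{lem:newton}, $p_\theta r$ comes from a section $s\in H^0(F,\cO_F(\rho c))$ with $s(O)\neq0$. As $B_\theta$ misses $Z$, the section $s$ is a unit multiple of $B_\theta^{m_P}$ near each $P\in F\cap B_\theta$, and the set of its other zeros is exactly $Z$. Theorem \ref{th:sub} now provides forms $G$ and $\tau$ over $K$ such that
$$Z=X\cap\{G=\tau=0\}.$$
Together with the $n-2$ equations of $X$ these are $n$ equations for $Z$.

\begin{para}
It remains to prove the smoothness assertion, which is needed for the induction. We claim that $G$ is smooth at every $P\in Z$. If $\mu_P=1$ this is part of Theorem \ref{th:sub}. If $\mu_P\geq2$, let $\mathfrak m$ be the maximal ideal of $\cO_{F,P}$. Since $k\geq2$, we have $r\equiv r(\widetilde h)\not\equiv0$ modulo $\mathfrak m^2$. Hence $G|_F=s\notin\mathfrak m^2$, and the claim follows.

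Denote the $n$ equations by $f_1,\ldots,f_n$, where $f_1$ has the smallest degree. At each point of $Z$ their differentials span a space of dimension at least $n-1$. For $j\geq2$ replace $f_j$ by $f_j+w_jf_1$, with general forms $w_j$. The new $f_2,\ldots,f_n$ have independent differentials along $Z$, and by Bertini they define a smooth curve outside $\{f_1=0\}$ as well. This ends the proof of Theorem \ref{th:main}. \qed
\end{para}

\begin{remark}
If a curve in $\bP^3_\C$ is the intersection of two surfaces, then its section by the generic plane of a general pencil is a set--theoretic complete intersection in $\bP^2$ over the function field of the pencil. By Theorem \ref{th:main} this necessary condition is satisfied by every curve. We claim nothing about the problem for the curves themselves; for recent work on it see \cite{Qu}.
\end{remark}

\begin{para}{\bf Question:} Does Theorem \ref{th:main} hold for $n\geq3$ over every field of characteristic zero? Our proof does not cover this case. Its only step which uses the restriction on $K$ is Proposition \ref{prop:ruling}, and the analogue of Theorem \ref{th:KS} over $\C$ is false \cite{Sr}.
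\end{para}

\end{document}
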